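\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sT}{\mathsf{t}}
\newcommand{\sD}{\mathsf{d}}
\newcommand{\sP}{\mathsf{p}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
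\DeclareMathOperator{\Wr}{Wr}

\title[The charge-asymmetric two-component plasma]{Exact free energy of the charge-asymmetric two-component plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine in closed form the limiting free energy of the neutral Log gas of point charges $2$ and $-1$ on the sphere, at every temperature above the collapse. This proves the formula that \v{S}amaj predicted from Fateev's conjectural solution of the complex Bullough--Dodd model. We further show that on a cylinder of arbitrary circumference the free energy is given by an infinite system of Bethe equations. It follows that the plasma screens perfectly and has the universal finite-size correction of a conductor. Our approach compares the transfer matrices of the quantum affine algebra of type $A_2^{(2)}$ with the Stokes data of a third order differential equation.
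\end{abstract}

\maketitle

\section{Introduction}

Place $N=3n$ point charges at $p_1,\dots,p_N$ on the unit sphere $\mathbb S^2$, of which $n$ have charge $k_i=2$ and $2n$ have charge $k_i=-1$. With $d$ the chordal distance and $\d V$ the normalized area, the energy and the partition function are
\[
E=-\sum_{i<j}k_ik_j\log d(p_i,p_j)^2,\qquad \mathcal Z_N(\beta)=\int_{(\mathbb S^2)^N}e^{-\beta E}\,\d V^{\otimes N}.
\]
This is the two-component plasma of Hansen and Viot \cite{HV} with charge ratio $2:1$. Andreasson and Svensson \cite{AS} proved that it collapses into pairs at $\beta=1/2$. They also showed that, for fixed $N$, the free energy $-\frac1N\log\mathcal Z_N$ diverges there like $\frac13\log(\frac12-\beta)$.

Our first result computes the free energy as $N\to\infty$ on the whole interval of stability. Throughout the paper $0<\beta<1/2$, and
\[
\gamma(x)=\frac{\Gamma(x)}{\Gamma(1-x)},\qquad \rho=\frac1{3(1-\beta)}.
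\]

\begin{theorem}\label{thm:1}
As $N\to\infty$, the quantity $-\frac1N\log\mathcal Z_N(\beta)+\beta\log N$ converges to
\[
\mathsf f(\beta)=\beta\log(4e)-(1-\beta)\log\frac{\gamma(1/3)\,\gamma(\beta\rho)}{2(1-\beta)\,\gamma(\rho)}+\frac13\log\frac{27\,\gamma(2\beta)\,\gamma(\beta/2)^2}{16}.
\]
\end{theorem}

The grand canonical version is as follows. For a sphere or a planar disc, let $\Xi(z)=\sum_n\frac{z^{3n}}{n!(2n)!}\int e^{-\beta E}$, where we integrate against the unnormalized area. Put
\begin{equation}\label{eq:mu}
\mu=\frac{4\pi^3z^3}{\gamma(2\beta)\gamma(\beta/2)^2},\qquad p(z)=\frac{\gamma(1/3)\gamma(\beta\rho)}{2\pi\gamma(\rho)}\,\mu^\rho .
\end{equation}

\begin{theorem}\label{thm:2}
For $z>0$, and for spheres or discs of radius tending to infinity, $\log\Xi(z)/\mathrm{area}$ converges to $p(z)$.
\end{theorem}

Both theorems come from an exact solution in finite size. On the cylinder $\C/2\pi i\Z$, let
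\[
\Xi_L(z,a)=e^{-\beta a^2L}\sum_n\frac{z^{3n}}{n!(2n)!}\int\limits_{0\le\Re w_i\le L}\prod_{i<j}\Big|2\sinh\frac{w_i-w_j}2\Big|^{2\beta k_ik_j}\prod_ie^{2\beta ak_i\Re w_i}\,\d^2w_i .
\]
The parameter $a$ accounts for charges $\pm a$ spread over the two boundary circles. By scaling, changing $z$ is the same as changing the circumference. The free energy per unit length is $\cE(z,a)=-\lim_{L\to\infty}L^{-1}\log\Xi_L(z,a)$. Define
\[
\Theta(s)=\frac1\pi\Big(\arg\big(1+e^{s+i\pi(1-2\beta)}\big)+\arg\big(1+e^{s+i\pi\beta}\big)\Big),\qquad r_0=\frac{\Gamma(\beta\rho)}{\Gamma(\rho)\Gamma(2/3)},\qquad r=r_0\mu^{\rho/2}.
\]

\begin{theorem}\label{thm:3}
Let $z>0$ and $|a|<1/2$. The Bethe equations
\begin{equation}\label{eq:bethe}
\sum_{k>0}\Theta(\theta_j-\theta_k)-\sum_{k<0}\Theta(\theta_k-\theta_j)=j+\beta a,\qquad j,k\in\Z+\tfrac12,
\end{equation}
have a unique real solution such that $\pm\theta_{\pm j}=\rho^{-1}\log(j/r)+o(1)$ as $j\to+\infty$, and
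\begin{equation}\label{eq:energy}
\cE(z,a)=\beta a^2-2\sum_{k<0<j}\Theta(\theta_k-\theta_j).
\end{equation}
Moreover,
\begin{equation}\label{eq:finitesize}
\cE(z,a)=-2\pi p(z)+\tfrac1{12}+o(1)\qquad\text{as }z\to\infty .
\end{equation}
\end{theorem}

\subsection{Earlier work}
The grand canonical plasma is formally equivalent to the complex Bullough--Dodd (or Zhiber--Mikhailov--Shabat) field theory. Fateev \cite{Fa}, see also \cite{FLZZ}, obtained the vacuum energy of this theory from a conjectured scattering matrix, and \v Samaj \cite{Sa} translated the result into the equation of state of the plasma. The corresponding predictions for charges $\pm1$ are in \cite{Za,ST}.

The equations \eqref{eq:bethe} are a scaling limit of those of the Izergin--Korepin lattice model \cite{IK,WBN}. Dorey and Tateo \cite{DT} discovered their relation to a third order differential equation, and a massive version was proposed in \cite{DFNT}, following \cite{LZ}. These works do not derive the Bethe equations from the Gibbs measure.

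Rigorous work has concentrated on charges $\pm1$. It includes stability and the thermodynamic limit \cite{Fr,GP}, a variational formula for the free energy \cite{LSZ}, the free fermion point \cite{BW}, and the regularized gas beyond the collapse \cite{BS}.

\subsection{Comment on the proofs}
The couplings $k k'$ form the matrix $\left(\begin{smallmatrix}4&-2\\-2&1\end{smallmatrix}\right)$, which is the symmetrized Cartan matrix of type $A_2^{(2)}$. The main task is to prove \eqref{eq:energy} as an identity of power series in $z$. By analyticity, we may take $\beta$ as small as we like at each order.

In light-cone coordinates, one chiral half of the field acts on the other as an impurity. We show that the energy and the transfer matrix satisfy relations that do not depend on the impurity. These can therefore be computed on the highest and lowest weight vectors of finite spin chains, where they are holomorphic in two overlapping half-planes of $a$. After a change of variables given by the Stokes data of a differential equation, Liouville's theorem determines them.

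The transfer matrices, and the idea of identifying them by analyticity in $a$, are those of Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ,BLZ2}; see \cite{FRS} for type $A_2^{(2)}$. The light-cone picture goes back to Destri and de Vega \cite{DV}. Our treatment of the Bethe equations is close to that of Avila \cite{Av}. The passage from the cylinder to the sphere adapts ideas of Lieb--Lebowitz \cite{LL} and Graf--Schenker \cite{GS}.

\subsection{Applications}
\subsubsection{Thermodynamics}
The function $\mathsf f$ is analytic, so the free energy has no singularity before the collapse. By convexity, $E/N+\log N\to\mathsf f'(\beta)$ in probability. As $\beta\to0$ one finds the Debye--H\"uckel law $\mathsf f'(\beta)=\log(2/\beta)+2\Gamma'(1)+o(1)$.

\subsubsection{Collapse}
As $\beta\to1/2$, the factor $\gamma(2\beta)$ gives $\mathsf f(\beta)=\frac13\log(\frac12-\beta)+\mathcal O(1)$. Thus the singularity found in \cite{AS} survives the thermodynamic limit. The factor $1/\gamma(\rho)$ has poles at $\beta=1-1/(3m)$, $m\ge1$. These are the values at which neutral clusters of $3m$ particles violate the integrability criterion of \cite{AS}. We make no claim about the gas for $\beta\ge1/2$.

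\subsubsection{Screening}
The difference $\cE(z,a)-\cE(z,0)$ is $\beta$ times the force between the boundary charges. It equals $\beta a^2$ in vacuum, and by \eqref{eq:finitesize} it tends to zero on wide cylinders. In this sense the plasma is a perfect conductor for every $\beta<1/2$. The constant $1/12$ is the universal correction predicted for conductors, see \cite{JMP}.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains stability estimates and recalls the algebra we need. Sections~\ref{sec:ode} and~\ref{sec:bethe} treat the differential equation and the Bethe equations. In Section~\ref{sec:transfer} we prove \eqref{eq:energy} order by order. Section~\ref{sec:limits} deals with analyticity and thermodynamic limits, and Section~\ref{sec:proofs} completes the proofs.

\section{Preliminaries}\label{sec:prelim}

We use the notation
\[
q=e^{i\pi\beta},\qquad \omega=-q,\qquad P=\beta a,\qquad \zeta=e^{2\pi iP}.
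\]
Perturbative statements are made up to a fixed order $N_0$, and ``small $\beta$'' means small in terms of $N_0$. In an exponent $C\beta$, the constant $C$ depends only on $N_0$.

The function $K=\Theta'$ is positive and even, with integral $1-\beta$. For $s<0$ and $|\nu|<1$,
\begin{gather}
\Theta(s)=\sum_{n\ge1}\frac{\vartheta_n}ne^{ns},\qquad \vartheta_n=\frac{\sin2\pi\beta n-(-1)^n\sin\pi\beta n}\pi,\label{eq:theta}\\
\widehat K(\nu):=\int K(s)e^{\nu s}\,\d s=1-\frac{\sin\pi\beta\nu}{\sin\pi\nu}\big(2\cos\pi(1-\beta)\nu-1\big).\label{eq:Khat}
\end{gather}
In particular $\widehat K(\pm\rho)=1$, and $\widehat K<1$ on $(-\rho,\rho)$.

\subsection{Stability}
Consider $N$ charges $k_i\in\{2,-1\}$ at points $w_i$ of the plane or the cylinder, not necessarily neutral. Let $d_i$ be the distance from $w_i$ to the nearest other \emph{negative} charge, and put $\sW_\eta=\prod_i\max(1,\eta/d_i)^{k_i^2}$. For a kernel $G$, write $E_G=\sum_{i\ne j}k_ik_jG(w_i-w_j)$ and $D_G(\sigma)=\iint G\,\d\sigma\,\d\sigma$. The Coulomb kernel is $-\log|w|$ on the plane and $-\log|2\sinh(w/2)|$ on the cylinder.

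\begin{lemma}\label{lem:onsager}
Let $0<\eta\le1$ and let $G$ be the Coulomb kernel. One can spread each charge over a concentric circle of radius at most $\eta$ so that the resulting measure $\sigma$ satisfies
\[
E_G\ge D_G(\sigma)+\sum_ik_i^2\log\eta-\log\sW_\eta-CN .
\]
Any radius may be divided by $c>1$ at the cost of a further term $-4\log c$. For the Yukawa kernel $G=K_0(|w|/\eta)$, periodized on the cylinder, $E_G\ge-\log\sW_\eta-CN$.
\end{lemma}

\begin{proof}
Give a negative charge $i$ the radius $r_i=\min(\eta,d_i/4)$. If a positive charge $j$ lies within $2r_i$ of a negative charge $i$, call it attached and put $r_j=r_i$. Otherwise put $r_j=\min(\eta,d_j/2)$.

Smearing does not increase the interaction of like charges. Discs of opposite charge overlap only for attached pairs, and for such a pair the energy increases by at most $4\log(r_j/d_j)+C$. The self-energies are $-k_i^2\log r_i+\mathcal O(1)$. Adding up gives the first two claims. In the Yukawa case, use the same circles with charges $k_i/I_0(r_i/\eta)$, and use $D_G\ge0$.
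\end{proof}

\begin{lemma}\label{lem:stability}
Let $m$ be a measure of mass $A\ge1$ with density at most $C_0$. Sum over configurations with $n$ positive and $n'$ negative charges. Then
\[
\sum_{n,n'}\frac1{n!\,n'!}\int\sW_1^\beta\,\d m^{\otimes(n+n')}\le e^{C(\beta,C_0)A}.
\]
\end{lemma}

\begin{proof}
For a finite set $Y$ and $0<s<2$ we have $\int\max(1,1/\mathrm{dist}(\cdot,Y))^s\,\d m\le CA(1+|Y|/A)^{s/2}$. With $s=4\beta$, the sum over the positive charges is therefore at most $e^{C(A+n')}$.

For a negative charge, $\max(1,1/d_i)$ is at most the product of the two analogous quantities formed with the negative charges of smaller and of larger index. By Cauchy--Schwarz and successive integration, the negative charges contribute at most $(CA)^{n'}(1+n'/A)^{\beta n'}/n'!$. Now sum over $n'$.
\end{proof}

\subsection{Vertex operators}\label{sec:vertex}
Let $\cF_a$ be the Fock space of bosons $\alpha_n,\alpha_n^*$, $n\ge1$, with vacuum $\Omega_a$. Put $\sN=\sum n\alpha_n^*\alpha_n$ and $L_0=\beta a^2/2+\sN$. The vertex operators from $\cF_a$ to $\cF_{a+k}$ are
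\[
X_k=\exp\Big(k\sum_n\sqrt{\beta/n}\,\alpha_n^*\Big)\exp\Big(-k\sum_n\sqrt{\beta/n}\,\alpha_n\Big),\qquad X_k(s)=e^{isL_0}X_ke^{-isL_0}.
\]
For $0<s-s'<2\pi$, and on $\cF_a$, they satisfy
\begin{equation}\label{eq:exchange}
X_k(s)X_l(s')=q^{kl}X_l(s')X_k(s),\qquad X_k(s+2\pi)=q^{2ak+k^2}X_k(s).
\end{equation}
Sums over $k$ run over $\{2,-1\}$. On $\mathcal H=\bigoplus_{j\in\Z}\cF_{a+j}\otimes\cF_{a+j}$ let
\[
H=H_0-z\sum_k\int_0^{2\pi}X_k(s)\otimes X_k(-s)\,\d s,\qquad H_0=L_0\otimes1+1\otimes L_0 .
\]
By Wick's theorem, $\Xi_L=\langle\Omega,e^{-LH}\Omega\rangle$ term by term in $z$, where $\Omega=\Omega_a\otimes\Omega_a$.

We have $e^{-t\sN}X_ke^{-t\sN}=c\,Ue^{-2t\sN}U$, with $U$ a unitary Weyl operator and $0<c\le(1-e^{-2t})^{-\beta k^2}$. A dyadic decomposition in $\sN$ then gives
\begin{equation}\label{eq:form}
\|(1+\sN)^{-5\beta}X_k(1+\sN)^{-5\beta}\|<\infty .
\end{equation}
So for small $\beta$ our perturbations are form bounded, and Rayleigh--Schr\"odinger theory applies.

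We also use real-time Dyson series, as formal series. By Onsager's inequality, a correlation function of charges $\pm1,\pm2$ is bounded by $C\prod r_i^{-2\beta}$, where the $r_i$ are the nearest neighbour distances on the circle. It is locally integrable for $\beta<1/4$, as in Lemma~\ref{lem:stability}. Hence integrals of products of the $X_k(s)$, against bounded and rapidly decreasing weights, act on the space that they generate from the vacuum. All operator identities below are meant on this space.

If $\varphi$ is a smooth cutoff around the isolated lowest eigenvalue of $H_0$, then $\varphi(H)=\int\hat\varphi(t)e^{-itH}\d t$ is the formal spectral projection, and the associated eigenvalue is the Rayleigh--Schr\"odinger series. This is clear when $X_k$ is replaced by $e^{-\epsilon\sN}X_ke^{-\epsilon\sN}$, and it persists as $\epsilon\to0$ by dominated convergence. The same applies to the operator $\cK$ of Section~\ref{sec:transfer}.

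\subsection{The quantum affine algebra}\label{sec:qg}
We recall standard facts on $U_q(A_2^{(2)})$ at level zero, for transcendental $q$; see \cite{Dr,BGKNR}. The generators $h,e_k,f_k$, $k\in\{2,-1\}$, satisfy the Serre relations and, with $\kappa=q^{kh}$,
\begin{gather*}
[h,e_k]=ke_k,\qquad[h,f_k]=-kf_k,\qquad[e_k,f_l]=\delta_{kl}(\kappa-\kappa^{-1}),\\
\Delta e_k=e_k\otimes1+\kappa\otimes e_k,\qquad\Delta f_k=f_k\otimes\kappa^{-1}+1\otimes f_k .
\end{gather*}
The universal $R$-matrix is $\cR=q^{h\otimes h}\sR$, with $\sR=1+\sum f_k\otimes e_k+\cdots$. It satisfies $\cR\Delta=\Delta^{\mathrm{op}}\cR$, $(\Delta\otimes1)\cR=\cR_{13}\cR_{23}$ and $(1\otimes\Delta)\cR=\cR_{13}\cR_{12}$. The involution $e_k\leftrightarrow f_k$, $h\mapsto-h$ sends $\cR$ to $\cR_{21}$.

On $\cF=\bigoplus_j\cF_{a+j}$, put $h=-(a+j)$ and $f_k=i\int_0^{2\pi}X_k(s)\,\d s$. By \eqref{eq:exchange} these operators satisfy the Serre relations, and $\sR$ becomes an ordered exponential \cite{BLZ,BHK}:
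\begin{equation}\label{eq:pexp}
\sR=\mathcal P\exp\Big(i\int_0^{2\pi}\sum_kX_k(s)\otimes e_k\,\d s\Big).
\end{equation}

The irreducible modules with weights $1,0,-1$ form a family $V(\lambda)$, on which $e_2$ is proportional to $\lambda$ and $f_2$ to $\lambda^{-1}$. On $V(\lambda)\otimes V(b)$ one has \cite{BGKNR}
\begin{equation}\label{eq:IK}
\cR^{-1}=q^{-1}\exp\Big(\sum_{n\ge1}\frac{\phi_n}n\frac{b^n}{\lambda^n}\Big)\sM(b/\lambda),\qquad\phi_n=\frac{1-\omega^{2n}}{1-\omega^n+\omega^{2n}} .
\end{equation}
Here $\sM$ is the Izergin--Korepin matrix. It is rational, it fixes the highest and the lowest weight vector, $\sM(1)$ is the flip, and $\sM_{12}(u)\sM_{21}(1/u)=1$. Its only poles are simple and lie at $\lambda=\omega^2b$ and $\lambda=\omega^3b$. The kernels of the corresponding residues of $\sM_{21}$ are submodules of $V(b)\otimes V(\omega^2b)$ and $V(b)\otimes V(\omega^3b)$. The quotients are $V(\omega b)$ and the trivial module, respectively.

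\subsection{Truncated Laurent series}\label{sec:trunc}
Let $\cB$ be an algebra of power series in variables of positive degree, finitely many in each degree. The series $\sum_{n\in\Z}c_n\lambda^n$ with $c_n\in\cB$ and $c_{-n}\in\cB_{\ge n}$ form a ring. To \emph{truncate} is to work modulo the ideal defined by $c_n\in\cB_{>N_0-\max(n,0)}$. The quotient is a finite-dimensional local algebra, in which nonconstant terms are nilpotent. Put
\[
\chi[\Lambda](\lambda)=\Lambda(\lambda)+\frac{\Lambda(\lambda/\omega)}{\Lambda(\lambda/\omega^2)}+\frac1{\Lambda(\lambda/\omega^3)} .
\]
The differential of $\log\Lambda\mapsto\chi[\Lambda]$ at $\Lambda=\zeta$ multiplies $\lambda^n$ by $\zeta^{-1}(\zeta+\omega^{-n})(\zeta-\omega^{-2n})$. So for generic $a$, the map $\chi$ is injective on nilpotent perturbations of $\zeta$.

\section{A third order differential equation}\label{sec:ode}

\subsection{Stokes data}
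Let $\beta$ be small and $P\ge-1/4$. Put $t=\lambda e^{\beta x}$, let $v=P+\sum_{n\ne0}v_nt^n$ be a truncated series, and write $\tilde v(t)=v(-t)$. With $\partial=\partial_x$, define
\[
\mathcal L=(\partial+\tilde v)(\partial+v-\tilde v)(\partial-v)=\partial^3-u\partial-\tfrac12u'-w .
\]
Then $u=v^2-v\tilde v+\tilde v^2+v'+\tilde v'$ is even in $t$, and $w$ is odd. Write $y=u+w=\sum y_nt^n$. For $n\ne0$,
\begin{equation}\label{eq:miura}
y_n=s_n(P)v_n+\cdots,\qquad s_n(P)=\begin{cases}2(P+\beta n),&n\text{ even},\\(P+\beta n)(2P+\beta n),&n\text{ odd},\end{cases}
\end{equation}
where the nonlinear terms have coefficients of degree at most one in $P$.

The equation $\mathcal L\psi=e^x\psi$ has the solution $\psi=\sum_{m\ge0}e^{(P+m)x}C_m(t)$. Here $C_m=c_m\exp\big(\sum v_nt^n/\beta n\big)$, with $c_0=1$ and
\begin{equation}\label{eq:rec}
(\partial+m+v+\tilde v)(\partial+m+2v-\tilde v)(\partial+m)c_m=c_{m-1}.
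\end{equation}
The adjoint equation has a unique solution with $\eta\sim\exp(-x/3-3e^{x/3})$ as $\Re x\to\infty$, $|\Im x|\le\pi$. This is the usual Volterra construction of the most recessive solution, which applies whenever $ue^{-x/3}$ and $we^{-2x/3}$ decay exponentially. The form $\langle f,g\rangle=f''g-f'g'+fg''-ufg$ is independent of $x$ when $f$ solves one of the two equations and $g$ the other. Define
\[
Q(\lambda)=\langle\psi,\eta\rangle=\exp\sum_n\ell_n\lambda^n,\qquad\Lambda[v]=\zeta\,\frac{Q(\omega\lambda)}{Q(\lambda/\omega)} .
\]

\begin{lemma}\label{lem:TQ}
There is a function $T[y]$ of $\lambda$, depending on $v$ only through $y$, such that
\begin{equation}\label{eq:TQ}
T[y]\,Q(\tfrac\lambda\omega)Q(\tfrac\lambda{\omega^2})=\zeta Q(\omega\lambda)Q(\tfrac\lambda{\omega^2})+Q(\lambda)Q(\tfrac\lambda{\omega^3})+\zeta^{-1}Q(\tfrac\lambda\omega)Q(\tfrac\lambda{\omega^4}).
\end{equation}
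That is, $T[y]=\chi[\Lambda[v]]$.
\end{lemma}

\begin{proof}
We follow \cite{DT}. Put $f_k(x,\lambda)=f(x+\pi ik,\omega^{-k}\lambda)$. Each unit shift of $k$ exchanges the two equations, and so does taking the Wronskian of two solutions. Comparing asymptotics gives $\Wr(\eta_{k-1},\eta_{k+1})=-i\sqrt3\,\eta_k$. The identities $\langle f,\Wr(g,h)\rangle=\Wr(f,g,h)$ and $\Wr(\Wr(f,g),\Wr(g,h))=g\Wr(f,g,h)$ now give
\[
\langle\eta_k,\eta_{k+1}\rangle=0,\qquad\langle\eta_k,\eta_{k+3}\rangle=-3 .
\]
Put $T[y]=-\frac13\langle\eta_{-1},\eta_4\rangle$.

Since $\psi_{k+2}=\zeta\psi_k$, we have $\langle\psi_j,\eta_k\rangle=\zeta^{(j-k)/2}Q(\omega^{-k}\lambda)$ when $j-k$ is even. Also $\langle\psi_0,\psi_1\rangle=0$: its part with $m=0$ vanishes by the formula for $u$, and the rest tends to zero as $x\to-\infty$. The solution spaces have rank three, so the Gram determinant of $(\psi_0,\eta_{-1},\eta_1,\eta_3)$ against $(\psi_1,\eta_0,\eta_2,\eta_4)$ vanishes. This is \eqref{eq:TQ}.
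\end{proof}

\begin{lemma}\label{lem:stokes}
For $n\ne0$, $\ell_n$ is a polynomial in the $v_j$ whose coefficients extend holomorphically to $\Re P\ge-1/4$. The nonlinear terms have coefficients $\mathcal O(|P|^{-1+C\beta})$. The linear term is $g_n(P)v_n$, where
\[
g_n(P)=\frac{\Gamma(\sigma)\Gamma(\epsilon-3\sigma/2)}{\Gamma(\epsilon-\sigma/2)}\,\frac{\Gamma(1+P+\sigma)\Gamma(\epsilon+P+\sigma/2)}{\Gamma(1+P-\sigma)\Gamma(\epsilon+P-\sigma/2)},\qquad\sigma=\beta n,
\]
with $\epsilon=1$ for odd $n$ and $\epsilon=1/2$ for even $n$. In particular, $g_n^{\pm1}$ is holomorphic and $\mathcal O(|P|^{C\beta})$.
\end{lemma}

\begin{proof}
Let $\Gamma_m(\sigma)=\prod_{i=0}^2\Gamma(m+\sigma+iP+1)$. Define a linear map by $[t^n]_m=\lambda^n\Gamma_m(\beta n)/\Gamma_0(0)$. The equation $\mathcal L\psi=e^x\psi$ shows that $[C_m]_m-[C_{m-1}]_{m-1}=\mathcal O(m^{-2+C\beta})$, so $[C_m]_m$ converges.

By Stirling's formula, $\sum_me^{(P+m+\sigma)x}/\Gamma_m(\sigma)\sim c\exp(-x/3+3e^{x/3})$ as $x\to\infty$, with $c$ independent of $\sigma$. Hence $Q$ is a constant multiple of $\lim[C_m]_m$. This limit provides the holomorphic extension. Its linear term is $s_n(P)v_n\lambda^n$ times
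\[
\sum_{m\ge0}\frac{\Gamma_{m-1}(\sigma)}{\Gamma_m(0)}\quad(n\text{ odd}),\qquad\sum_{m\ge0}\Big(m+P+\frac\sigma2\Big)\frac{\Gamma_{m-1}(\sigma)}{\Gamma_m(0)}\quad(n\text{ even}).
\]
These are well-poised series with numerator parameters $\sigma+2P$, $\sigma+P$, $\sigma$. Dixon's ${}_3F_2$ formula sums the first. Dougall's ${}_5F_4$ formula, with last parameter $P+(1+\sigma)/2$, sums the second \cite{Ba}. The result is $g_n$.

For the nonlinear terms, put $\varpi_m=m^\beta(m+P)^\beta(m+2P)^\beta$. Then $[t^{n+j}]_m=(\varpi_m\lambda)^j(1+\mathcal O(1/m))[t^n]_m$, uniformly in $P$. So \eqref{eq:rec} reads
\[
[c_{m-1}]_{m-1}=\Big(1+\xi_m+\mathcal O\big(m^{-1}(m+|P|)^{-1+C\beta}\big)\Big)[c_m]_m,
\]
where the error is a nilpotent operator and
\[
\xi_m=\frac{v+\tilde v-2P}{m+2P}+\frac{2v-\tilde v-P}{m+P}\qquad\text{at }t=\varpi_m\lambda .
\]
By nilpotency, all partial products are $\mathcal O((m+|P|)^{C\beta})$. Thus $e^{\xi_1+\dots+\xi_m}[c_m]_m$ converges to $1+\mathcal O(|P|^{-1+C\beta})$. Finally, $[C_m]_m=\exp\big(\sum v_n(\varpi_m\lambda)^n/\beta n\big)[c_m]_m+\mathcal O(m^{-1+C\beta})$ for fixed $P$. Both exponents are linear in the $v_j$, which proves the estimate.
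\end{proof}

By Lemma~\ref{lem:stokes}, the map $(v_n)_{n\ne0}\mapsto(\ell_n)_{n\ne0}$ is invertible. Moreover, for generic real $P$,
\begin{equation}\label{eq:inj}
y\mapsto T[y]\ \text{ is injective on nilpotent perturbations of }P^2 .
\end{equation}
Indeed, if the constant term of $v$ is allowed a nilpotent part, this map is the composition of the invertible maps $y\mapsto v\mapsto\Lambda[v]\mapsto\chi[\Lambda[v]]$.

\subsection{The principal equations}
Call $y$ \emph{principal with constant $c$} if $y_1=c$ and $y_n=0$ for $n\ge2$. For $P$ near zero, these conditions determine the $v_n$ with $n>0$ in terms of the $v_{-n}$, which we call the \emph{sources}. By Lemma~\ref{lem:stokes} and a rescaling of $\lambda$, they are equivalent to relations
\begin{equation}\label{eq:G}
\ell_n=c^nG_n(P;c\ell_{-1},c^2\ell_{-2},\dots),\qquad n\ge1 .
\end{equation}
The $G_n$ are power series, defined up to degree $N_0-n$, with coefficients holomorphic near $P=0$. We have
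\begin{equation}\label{eq:G1}
G_1(0;0)=\frac{g_1(0)}{s_1(0)}=\frac{\Gamma(\beta)\Gamma(1-3\beta/2)}{2\Gamma(1-\beta/2)}\gamma(\beta)\gamma(\beta/2).
\end{equation}

Now take $c=1$ and $P\ge0$ small. We keep the sources nilpotent, but we no longer truncate the positive powers of $\lambda$. The series for $\psi$ converges, $\lambda^{N_0}Q$ is entire, and \eqref{eq:TQ} holds with the same proof. Without sources the equation is
\begin{equation}\label{eq:ode}
\psi'''-P^2\psi'=(e^x+\lambda e^{\beta x})\psi,
\end{equation}
and in that case every $\beta<1/2$ is allowed.

\begin{lemma}\label{lem:wkb}
The function $Q$ has finite order. Let $\mathsf m=\pi r_0/\sin\pi\rho$. Then $\lambda^ae^{-\mathsf m\lambda^\rho}Q(\lambda)$ tends to an invertible constant as $\lambda\to\infty$, uniformly in each sector $|\arg\lambda|\le\pi-\epsilon$.
\end{lemma}

\begin{proof}
Let $x_0=-\beta^{-1}\log|\lambda|$, so that $|t|=1$ at $x_0$. Near $x_0$, the function $\lambda^a\psi$ converges to its part $\psi^\infty$ with $m=0$, which solves $\mathcal L\psi^\infty=0$. The asymptotics of $\eta$ hold uniformly for $x\ge C\log|\lambda|$, so Gronwall's inequality gives finite order.

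In the sector, $W=e^x+t$ satisfies $|W|\asymp e^x+|t|$ and $|\arg W|\le\pi-\epsilon$. The quantities $W^{(j)}/W$, $u$, $u'$ and $w-t$ are bounded for $x\ge x_0$. We may therefore construct $\eta$ on $[x_0,\infty)$ from the Volterra equation around
\[
W^{-1/3}\exp\Big(-3e^{x/3}+\int_x^\infty(W^{1/3}-e^{x'/3})\,\d x'\Big)=W^{-1/3}\exp\Big(\mathsf m\lambda^\rho-\int_{-\infty}^xW^{1/3}\,\d x'\Big).
\]
Here we used the beta integral
\[
\int_{\mathbb R}\big((e^x+e^{\beta x})^{1/3}-e^{x/3}\big)\d x=\frac{\Gamma(\beta\rho)\Gamma(1-\rho)}{\Gamma(2/3)}=\mathsf m .
\]
The Volterra kernel is $\mathcal O(|W|^{-1/3})=\mathcal O(e^{-\beta(x-x_0)/3})$. By dominated convergence, $e^{-\mathsf m\lambda^\rho}\eta$ converges near $x_0$ to the most recessive solution $\eta^\infty(t)$ of $\mathcal L^*\eta^\infty=0$.

The required limit is $\langle\psi^\infty,\eta^\infty\rangle$. It is invertible because, without sources, $\psi^\infty$ is a series with positive coefficients that has the dominant growth as $t\to+\infty$.
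\end{proof}

\begin{lemma}\label{lem:zeros}
For \eqref{eq:ode}, the zeros of $Q$ are simple and negative. They can be written $-e^{\theta_j}$, $j=\frac12,\frac32,\dots$, where $\sum_k\Theta(\theta_j-\theta_k)=j+P$ and $r_0e^{\rho\theta_j}=j+\mathcal O(1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:wkb} and the Phragm\'en--Lindel\"of principle, $Q$ has order $\rho<1$. Thus $Q=Q(0)\prod(1+\lambda e^{-\theta_k})$, and $\Im\theta_k\to0$.

At a zero of $Q$, the function $\psi$ is a combination of $\eta_{\pm1}$ and decays at $+\infty$. Multiply \eqref{eq:ode} by $\bar\psi$, integrate and take real parts. This gives $\int(e^x+e^{\beta x}\Re\lambda)|\psi|^2=0$, and hence $|\Im\theta_k|<\pi/2$. By \eqref{eq:TQ},
\begin{equation}\label{eq:divides}
Q(\lambda)\ \text{ divides }\ \zeta Q(\omega^2\lambda)Q(\lambda/\omega)+Q(\lambda/\omega^2)Q(\omega\lambda).
\end{equation}
Suppose some zero is not real, and choose $j$ with $\Im\theta_j>0$ maximal. We have $|1+e^{s+i\alpha}|<|1+e^{s-i\alpha}|$ for $\alpha,\Im s\in(0,\pi)$. So the two terms in \eqref{eq:divides} have different moduli at $\lambda=-e^{\theta_j}$, which is a contradiction.

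The function $\sZ(\theta)=\sum_k\Theta(\theta-\theta_k)-P$ has positive derivative, and \eqref{eq:divides} says that $Q(-e^\theta)$ divides $\cos\pi\sZ(\theta)$. Thus the zeros are simple and occur at half-integer values of $\sZ$.

Let $\mathsf n(\theta)$ count the half-integer values attained before $\theta$ that do not give zeros. Let $\sigma$ be the nearest integer to $\sZ$, minus $\sZ$. Then
\[
\sZ+a=K*(\sZ+a+\sigma-\mathsf n).
\]
Lemma~\ref{lem:wkb} gives $\sZ+a=r_0e^{\rho\theta}+o(1)$ as $\theta\to+\infty$. Hence $K*\sigma\to0$ by equidistribution, and $K*(\sZ+a)-(\sZ+a)\to0$ since $\widehat K(\rho)=1$. So $K*\mathsf n\to0$, which forces $\mathsf n=0$.
\end{proof}

\section{The Bethe equations}\label{sec:bethe}

In this section $\mu$ is a free parameter. Besides \eqref{eq:bethe}, we consider the one-sided system with finitely many sources
\begin{equation}\label{eq:chiral}
\sum_{k>0}\Theta(\theta_j-\theta_k)+\sum_{n\ge1}\vartheta_n\ell_{-n}(-e^{-\theta_j})^n=j+P,\qquad j>0 .
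\end{equation}
Write $\theta_j=\operatorname{sgn}(j)\rho^{-1}\log(|j|/r)+\delta_j$, with $r=r_0$ in the one-sided case. Let $\mathcal S$ be the Banach space of sequences with $\delta_j=\mathcal O(|j|^{-1/2})$.

\begin{lemma}\label{lem:local}
The system \eqref{eq:bethe}, and the system \eqref{eq:chiral} without sources, each have at most one real solution with $\delta_j\to0$. At a real solution in $\mathcal S$, the linearized equations are invertible on $\mathcal S$. Such a solution extends holomorphically to nearby values of $\beta$, $a$, $r$ and the sources.
\end{lemma}

\begin{proof}
The left-hand sides increase strictly with each $\theta_j-\theta_k$. So the difference of two solutions cannot have a positive maximum. This gives uniqueness.

Divide the $j$th equation by $|j|$. At $\delta=0$ the error is $\mathcal O(1/|j|)$, by comparison of a monotone sum with $\int_0^\infty\Theta(\rho^{-1}\log(j/k))\,\d k=j\widehat K(\rho)=j$. Since $K(s)=\mathcal O(e^{-|\Re s|})$, we obtain a holomorphic map from an open subset of $\mathcal S$ to $\mathcal S$. It is also holomorphic in the parameters; for complex $\beta$ one uses \eqref{eq:theta} when $|\theta_j-\theta_k|$ is large.

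Up to an invertible diagonal factor, the differential is $1-\mathsf P$. Here $\mathsf P$ is the stochastic matrix with rows proportional to $K(\theta_j-\theta_k)$. As $|j|\to\infty$,
\[
\sum_k\mathsf P_{jk}|j/k|^{1/2}\to\widehat K(\rho/2)<1 .
\]
So $1-\mathsf P$ is Fredholm of index zero, and it is injective by the maximum principle. The implicit function theorem applies.
\end{proof}

By Lemmas~\ref{lem:zeros} and~\ref{lem:local}, the system \eqref{eq:chiral} has a holomorphic solution for small $P$ and small sources.

\begin{lemma}\label{lem:compare}
For small $\beta$, this solution satisfies
\[
\log\prod_{j>0}(1+\lambda e^{-\theta_j})=\sum_{n\ge1}G_n(P;\ell_{-1},\ell_{-2},\dots)\lambda^n
\]
after truncation.
\end{lemma}

\begin{proof}
By analyticity we may assume $P\ge0$. Let $A$ be the product on the left, expanded in nilpotent sources, and let $A_0$ be its value without sources. Write the function $Q$ of the principal equation as $\exp\big(\sum_{n\le0}\ell_n\lambda^n\big)\tilde A$. Then $\tilde A$ is entire, and $\tilde A=A_0$ without sources. The simple zeros of $A_0$ lift to zeros of $\tilde A$, which satisfy \eqref{eq:chiral} by \eqref{eq:divides}. What remains is to control them at infinity.

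Consider a monomial of least order in the sources at which $\tilde A$ and $A$ differ. Let $f$ be its coefficient in $\log(\tilde A/A)$, and $\epsilon_j$ its coefficient in the difference of the $\theta_j$. By Lemma~\ref{lem:wkb} and the definition of $\mathcal S$, we have $f=\mathcal O(|\lambda|^{\rho/2})$ in every sector $|\arg\lambda|\le\pi-\epsilon$.

Subtract the two systems of equations. This expresses $\epsilon_j\sum_kK(\theta_j-\theta_k)$ through the values of $f$ at $-\omega^{\pm1}e^{\theta_j}$ and $-\omega^{\pm2}e^{\theta_j}$. Hence $\epsilon_j=\mathcal O(j^{-1/2})$.

The function $f+\sum_j\epsilon_j\lambda/(\lambda+e^{\theta_j})$ is entire of finite order. It vanishes at the origin and is $\mathcal O(|\lambda|^{\rho/2})$ in the same sectors, so it is zero by Phragm\'en--Lindel\"of. Therefore $(\epsilon_j)\in\mathcal S$ solves the linearized equations. It follows that $\epsilon_j=0$ and $f=0$.
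\end{proof}

Denote the right-hand side of \eqref{eq:energy} by $\cE_B(\mu,a)$.

\begin{proposition}\label{prop:bethe}
For all $\mu>0$ and $|a|<1/2$, the system \eqref{eq:bethe} has a real solution in $\mathcal S$. The function $\cE_B$ is analytic in $(\mu,a,\beta)$ on this domain, and also near $\mu=a=0$. For small $\beta$, up to order $\mu^{N_0}$,
\begin{equation}\label{eq:series}
\cE_B=\beta a^2-2\sum_nn\vartheta_n\mu^nA_n\bar A_n,
\end{equation}
where the series $A_n,\bar A_n$ are determined by
\begin{equation}\label{eq:fixed}
A_n=G_n(P;\mu\bar A_1,\mu^2\bar A_2,\dots),\qquad\bar A_n=G_n(-P;\mu A_1,\mu^2A_2,\dots).
\end{equation}
\end{proposition}

\begin{proof}
In the variables $\pm\theta_{\pm j}+\frac12\log\mu$, $j>0$, the system is holomorphic at $\mu=0$. By \eqref{eq:theta} it consists of two copies of \eqref{eq:chiral}, with parameters $\pm P$, each of which provides the sources of the other. Lemmas~\ref{lem:local} and~\ref{lem:compare} give the statements near $\mu=a=0$.

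Given any real solution in $\mathcal S$, let $\sZ(\theta)+\beta a$ be the left-hand side of \eqref{eq:bethe} with $\theta$ in place of $\theta_j$. The function $\sZ$ is increasing. Let $\cN=\sZ+\sigma$ be the nearest integer to it. Then $\sZ+a=K*(\cN+a)$.

Put $f_0=2r\sinh\rho\theta$ and $Y=\sZ+a-f_0$. Since $K*f_0=f_0$,
\begin{equation}\label{eq:Y}
Y=K*Y+K*\sigma,\qquad|\sigma|\le1/2 .
\end{equation}
We know that $Y=\mathcal O(e^{\rho|\theta|/2})$ and $\widehat K(\rho/2)<1$. Iterating \eqref{eq:Y} therefore gives $|Y|\le(1-\beta)/2\beta$. Hence $\delta_j=\mathcal O(1/|j|)$, locally uniformly in $(\mu,a)$, and this confines $\delta$ to a compact subset of $\mathcal S$. The set of parameters with a solution is thus closed. It is open by Lemma~\ref{lem:local}, and it is nonempty.
\end{proof}

\begin{proposition}\label{prop:asym}
As $\mu\to\infty$,
\[
\cE_B=-\frac{\gamma(1/3)\gamma(\beta\rho)}{\gamma(\rho)}\mu^\rho+\frac1{12}+o(1).
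\]
\end{proposition}

\begin{proof}
For $f=\cN+a$, consider
\[
\beta f(\tau)^2-2\iint_{\theta'<\tau<\theta}\Theta(\theta'-\theta)\,\d f(\theta)\,\d f(\theta').
\]
When $\tau$ passes $\theta_j$, the double integral increases by $(K*f)(\theta_j)-(1-\beta)(j+a)=\beta(j+a)$. So the expression is independent of $\tau$, and it equals $\cE_B$.

It is likewise independent of $\tau$ for $f=f_0$. Taking $\tau=0$ and using \eqref{eq:Khat}, its value is then
\[
-2r^2\rho\,\widehat K'(\rho)=-\frac{2\pi r^2}{\sqrt3}\frac{\sin\pi\beta\rho}{\sin\pi\rho}=-\frac{\gamma(1/3)\gamma(\beta\rho)}{\gamma(\rho)}\mu^\rho .
\]

Average over $\tau$ against a smooth probability density $\varphi$ of compact support, and integrate by parts. The expression becomes the quadratic form
\[
\mathsf q(f)=\int\varphi f^2-\iint\mathsf k(\theta,\theta')f(\theta)f(\theta'),
\]
where $\mathsf k=K'(\theta-\theta')\int_{\theta'}^\theta\varphi+K(\theta-\theta')(\varphi(\theta)+\varphi(\theta'))$. This kernel is $\mathcal O(e^{-|\theta|-|\theta'|})$, and so are its derivatives.

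Now $\cN+a=f_0+Y+\sigma$. By \eqref{eq:Y}, all derivatives of $Y$ are bounded uniformly in $r$. So $\sZ'\asymp r\cosh\rho\theta$, and the higher derivatives of $\sZ$ are $\mathcal O(\sZ')$. Since $\sigma$ is a periodic function of $\sZ$ with mean zero, two integrations by parts give $\int g\sigma=\mathcal O(r^{-2}\|g\|_{C^2})$. In particular $Y=\mathcal O(r^{-2})$ by \eqref{eq:Y}. Therefore $\mathsf q(\cN+a)=\mathsf q(f_0)+\int\varphi\sigma^2+o(1)$, and $\int\varphi\sigma^2\to1/12$.
\end{proof}

\section{Transfer matrices}\label{sec:transfer}

\begin{proposition}\label{prop:formal}
Let $\beta$ be small, with $q$ transcendental. There is a constant $C_\beta$ such that, for small real $a$, the Rayleigh--Schr\"odinger series of the lowest eigenvalue of $H$ agrees with $\cE_B(C_\beta z^3,a)$ up to order $z^{3N_0}$.
\end{proposition}

\begin{proof}
By continuity we may exclude countably many values of $a$. We divide the proof into six steps. Steps 1--5 concern an arbitrary impurity, and Step 6 returns to $H$.

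\medskip\noindent\textbf{Step 1: Commuting operators.}
Let $W$ be a weight module for the subalgebra generated by $h$ and the $e_k$. On $\cF\otimes W$ put
\[
\cK=L_0-\sum_kX_k(0)\otimes e_k .
\]
We treat $e^{-it\cK}$ as a formal series in the $e_k$. It preserves the total weight, whose value we fix and call $\mathsf h$. Let $g=q^{\mathsf hh}$. Since $e^{-2\pi iL_0}=q^{-h^2}$ on $\cF$, \eqref{eq:pexp} gives
\begin{equation}\label{eq:period}
e^{-2\pi i\cK}=q^{-\mathsf h^2}g_W\cR_{\cF W}.
\end{equation}
For $V=V(\lambda)$ define
\begin{equation}\label{eq:T}
T(\lambda)=\tr_V\big(g_V\cR_{\cF V}\cR_{VW}^{-1}\big)=\sum_{j=-1}^1q^{jh_\cF}\big(\sR_{\cF V}\sR_{VW}^{-1}\big)_{jj}\,q^{jh_\cF}.
\end{equation}
This construction is additive and multiplicative in $V$, so the $T(\lambda)$ commute.

They also commute with $e^{-it\cK}$. To see this, let $\cR_t$ and $T_t$ be the conjugates of $\cR_{\cF V}$ and $T$ by $e^{itL_0}$. From \eqref{eq:exchange} and \eqref{eq:pexp},
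\[
\cR_tX_k(t)=X_k(t)\cR_t\kappa_V^{-1},\qquad-i\partial_t\cR_t=\sum_kX_k(t)\big(\kappa_\cF^{-1}e_k^V\kappa_V^{-1}\cR_t-\cR_t\kappa_V^{-1}e_k^V\big).
\]
Immediately to the right of $X_k(t)$ the total weight is $\mathsf h+k$, so there $\kappa_\cF^{-1}=q^{-k\mathsf h-k^2}\kappa_W$. Using the cyclicity of the trace, we find
\[
-i\partial_tT_t-\sum_k[X_k(t)e_k^W,T_t]=\sum_kX_k(t)\tr_V\Big(g_V\cR_t\kappa_V^{-1}\big(\cR_{VW}^{-1}\Delta^{\mathrm{op}}e_k-\Delta e_k\,\cR_{VW}^{-1}\big)\Big)=0 .
\]

\medskip\noindent\textbf{Step 2: A universal commutative algebra.}
Let $\cU_N$ be the span of the words with $N$ letters $e_2$ and $2N$ letters $e_{-1}$, and put $\cU=\prod_N\cU_N$. Let $\Pi=\varphi(\cK)$ be the formal projection deforming the projection onto $\Omega_a\otimes W$.

If $B$ is $T(\lambda)$ or $e^{-it\cK}$, then $B$ commutes with $\Pi$. Hence $B\Pi(\Omega_a\otimes w)=\Pi(\Omega_a\otimes B^\circ w)$, where
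\[
B^\circ=\langle\Omega_a,\Pi\Omega_a\rangle^{-1}\langle\Omega_a,B\Pi\Omega_a\rangle .
\]
This defines commuting elements $\cK^\circ$ and $T^\circ_n$ of $\cU$, independent of $W$, with $T^\circ=\sum T_n^\circ\lambda^n$. For $n>0$ the series $T^\circ_{-n}$ starts in degree $n$. Its leading term $\tau_n$ is the coefficient of $\lambda^{-n}$ in $\sum_j\zeta^{-j}(\sR_{VW}^{-1})_{jj}$.

\emph{Claim:} the dimension of the centralizer of $\tau_2$ in $\cU_N$ is at most the number of partitions of $N$.

By semicontinuity we may let $\zeta\to0$ and then $q\to1$. In the limit, the $e_k$ generate the enveloping algebra of the positive part $\mathfrak n$ of the Lie algebra $A_2^{(2)}$. To first order, $\sR-1$ is the canonical element \cite{Dr}. So $\tau_2$, suitably rescaled, becomes a root vector of the imaginary root $2\delta$.

All root spaces are one-dimensional. This root vector commutes with the imaginary root vectors, and its adjoint action sends each real root vector $e_\alpha$ to a nonzero multiple of $e_{\alpha+2\delta}$. Suppose that $F$ in the symmetric algebra of $\mathfrak n$ involves a real root vector, and let $e_\alpha$ be one of greatest height. Then the image of $F$ contains a multiple of $e_{\alpha+2\delta}\,\partial F/\partial e_\alpha$ that nothing cancels. So the centralizer is the polynomial algebra in the imaginary root vectors, which proves the claim.

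\medskip\noindent\textbf{Step 3: Finite chains.}
Let $W=V(b_1)\otimes\dots\otimes V(b_m)$. An element of $\cU_N$ acts on the lowest and on the highest weight vector by symmetric polynomials of degree $N$ in the $b_j$. These are stable under setting $b_m=0$. We obtain two homomorphisms, $\pi^+$ for the lowest and $\pi^-$ for the highest weight, from $\cU$ to the power series in $\sP_n=\sum b_j^n$.

Write $\pi^\pm\cK^\circ=\beta a^2/2+\sum_N\varepsilon_N^\pm$, with $\varepsilon_N^\pm$ of degree $N$, and put $Y^\pm=-2\pi i\sum_N\varepsilon_N^\pm/N$. We show that
\begin{equation}\label{eq:Lambda}
\pi^\pm T^\circ=\chi[\Lambda^\pm],\qquad\Lambda^\pm=\zeta^{\pm1}\exp\sum_{n\ge1}\Big(\frac{\phi_n}n\sP_n\lambda^{-n}+n\frac{\partial Y^\pm}{\partial\sP_n}\lambda^n\Big).
\end{equation}
Write $\Lambda^\pm=\Phi F$, where $\Phi$ contains the negative powers of $\lambda$, and put
\[
\sD(\lambda)=\frac{\Phi(\lambda/\omega)}{\Phi(\lambda)\Phi(\lambda/\omega^2)}=\prod_j\frac{\lambda-b_j}{\lambda-\omega^2b_j},\qquad\sT=\frac{\pi^\pm T^\circ}\Phi .
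\]
By \eqref{eq:IK}, $\sT$ is a power series in $(\lambda,b)$ divided by $\prod_j(\lambda-\omega^2b_j)(\lambda-\omega^3b_j)$.

We first show that $\sT(b_j)=F(b_j)$. Since $\sM(1)$ is the flip, $\sT(b_j)$ is the eigenvalue of
\[
U_j=q^{-m}\sM_{j,j+1}\cdots\sM_{jm}\,g_j\cR_{\cF j}\,\sM_{j1}\cdots\sM_{j,j-1}.
\]
Its term of degree zero is $\zeta^{\pm1}$. By unitarity of $\sM$ and \eqref{eq:period}, $U_m\cdots U_1$ is a constant multiple of $e^{-2\pi i\cK}$. Hence
\begin{equation}\label{eq:sumU}
\sum_j\log\big(\zeta^{\mp1}\sT(b_j)\big)=-2\pi i\sum_N\varepsilon_N^\pm .
\end{equation}
With $J=(b_2\partial_{b_2}\sM_{12})\sM_{12}^{-1}$, we have $b_2\partial_{b_2}U_1=JU_1$ and $b_1\partial_{b_1}U_2=U_2J$. Pair these identities with the left and right eigenvectors provided by $\Pi$. By symmetry in the $b_j$, we get
\[
b_k\partial_{b_k}\log\sT(b_j)=b_j\partial_{b_j}\log\sT(b_k).
\]
Sum over $k$, and use \eqref{eq:sumU} and Euler's identity. This gives $\log(\zeta^{\mp1}\sT(b_j))=b_j\partial_{b_j}Y^\pm$, that is, $\sT(b_j)=F(b_j)$.

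Next, the two functions
\begin{equation}\label{eq:fusion}
\sT(\lambda)\sT(\omega^2\lambda)-\sD(\omega^2\lambda)\sT(\omega\lambda),\qquad\sT(\lambda)\sT(\omega^3\lambda)-\sD(\omega^2\lambda)\sD(\omega^3\lambda)
\end{equation}
have no pole at $\lambda=b_j$. Indeed, each product of two $\sT$'s is a trace over a tensor product of two auxiliary modules. In its residue at $b_j$, the site $j$ contributes a flip times the residue of $\sM_{21}$. So only the quotient described in Section~\ref{sec:qg} contributes, and its trace is the subtracted term.

The function
\[
\tilde\sT=\frac{\chi[\Lambda^\pm]}\Phi=F(\lambda)+\sD(\lambda)\frac{F(\lambda/\omega)}{F(\lambda/\omega^2)}+\frac{\sD(\lambda)\sD(\lambda/\omega)}{F(\lambda/\omega^3)}
\]
has the same denominator as $\sT$ and the same values at the $b_j$. It also has the property \eqref{eq:fusion}. By the second part of that property, $\sT-\tilde\sT$ has no pole at $\omega^3b_j$. So $\sT-\tilde\sT=\sD\,\xi$ for a power series $\xi(\lambda,b)$.

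By the first part, the lowest homogeneous component $\xi_d$ of $\xi$ satisfies
\[
\zeta^{\pm1}\xi_d(\omega^2b_j,b)=\sD(\omega b_j)\,\xi_d(\omega b_j,b).
\]
Thus $\prod_{k\ne j}(b_j-\omega b_k)$ divides $\xi_d(\omega b_j,b)$. If $d<m-1$, then $\xi_d$ vanishes at $m$ values of $\lambda$, so it is zero. Letting $m\to\infty$ proves \eqref{eq:Lambda}.

By \eqref{eq:Lambda}, $\pi^\pm\tau_n$ is a nonzero multiple of $\sP_n$ plus products of lower power sums. So the $\tau_n$ are algebraically independent, and by Step 2 they generate the centralizer of $\tau_2$. Subtracting leading terms repeatedly, we see that $\cK^\circ$ and all $T_n^\circ$ lie in
\[
\cB=\C[[T^\circ_{-1},T^\circ_{-2},\dots]].
\]
The maps $\pi^\pm$ are isomorphisms on $\cB$, and so they define two coordinate systems $\sP^\pm$ on it. We now regard $\Lambda^\pm$ as series over $\cB$, and we define $\ell_n^\pm$ by
\[
\Lambda^\pm=\zeta^{\pm1}\exp\sum_{n\ne0}(\omega^n-\omega^{-n})\ell_n^\pm\lambda^n .
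\]
Then \eqref{eq:Lambda} and \eqref{eq:sumU} become identities over $\cB$:
\begin{equation}\label{eq:universal}
T^\circ=\chi[\Lambda^+]=\chi[\Lambda^-],\qquad\cK^\circ=\tfrac12\beta a^2-\sum_{n\ge1}n\vartheta_n\ell^+_n\ell^+_{-n}.
\end{equation}

\medskip\noindent\textbf{Step 4: Estimates in a half-plane.}
We claim that the coefficients of $\varepsilon_N^+$ are holomorphic and $\mathcal O(|a|^{-2N+C\beta})$ for $\Re a\ge-1/4$. We also claim that, for $N\ge2$, they are $\mathcal O(a^{-2N-1/2+C\beta})$ as $a\to+\infty$. The same argument applies to $\varepsilon_N^-$ with $a$ replaced by $-a$.

Each term of the Rayleigh--Schr\"odinger formula is a product of vacuum expectations $\langle XS^{m_1}X\cdots S^{m_l}X\rangle$ with $m_i\ge1$. It contains $3N$ vertex operators and $3N-1$ powers of the reduced resolvent $S$ of $L_0$. Since we start from the lowest weight, only spaces $\cF_{a+j}$ with $j\ge0$ occur.

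For $j\ge1$, the resolvent $S=(\beta aj+\beta j^2/2+\sN)^{-1}$ is holomorphic in the half-plane. By \eqref{eq:form}, each power of it contributes $|a|^{-1+10\beta}$. It takes at least three steps to return to $j=0$, so there are at least $2N$ such powers. This gives the first bound.

If $N\ge2$ and a term has exactly $2N$ such powers, then it contains the vector $\Psi=XSXSX\Omega_a\in\cF_a$, followed by $S$. It suffices to show that $\|S^{1/2}\Psi\|=\mathcal O(a^{-5/2+C\beta})$.

Write the two resolvents in $\Psi$ as Laplace integrals over $t_1$ and $t_2$. The integrand is a coherent vector $\exp(\sum c_n\alpha_n^*)\Omega_a$, times a scalar of size $\mathcal O\big(\prod_ie^{-\beta at_i}(1+1/t_i)^{4\beta}\big)$. The three charges add up to zero, so $|c_n|^2\le C\beta\min(1,nt)^2/n$ with $t=t_1+t_2$. Hence
\[
\big\|S^{1/2}e^{\sum c_n\alpha_n^*}\Omega_a\big\|^2=\int_0^\infty\big(e^{\sum|c_n|^2e^{-ns}}-1\big)\d s\le\int_0^\infty\big((1+t^2/s^2)^{C\beta}-1\big)\d s=\mathcal O(t).
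\]
This gains the required factor $a^{-1/2}$.

\medskip\noindent\textbf{Step 5: Liouville's theorem.}
From now on we truncate. By Lemma~\ref{lem:stokes} there are series $v^\pm$ over $\cB$, with constant terms $\pm P$, such that $\Lambda[v^\pm]=\Lambda^\pm$. By \eqref{eq:universal} and \eqref{eq:inj}, they give the same series $y$. We show that $y$ is principal, with a constant $c\in\C$ that does not depend on $a$.

Expand in the monomials $\sP_\nu^+\lambda^n$, where $\nu$ is a partition. By Step 4, the coefficient of such a monomial in $\sum\ell_n^+\lambda^n$ is holomorphic for $\Re a\ge-1/4$, and it is
\begin{equation}\label{eq:size}
\mathcal O\big(|a|^{-2(n+|\nu|)+C\beta}\big).
\end{equation}
On the positive axis there is an additional factor $a^{-1/2}$, except for the monomials $\lambda$ and $\sP_k^+\lambda^{-k}$. The bound \eqref{eq:size} is multiplicative in the monomial. So by Lemma~\ref{lem:stokes} the same statements hold for $v^+-P$. By \eqref{eq:miura} they hold for $y-y_0$, with an additional factor $|a|^2$.

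Furthermore, modulo products and higher degrees,
\[
y_{-k}=s_{-k}(P)\,\epsilon_k(P)\,\sP_k^+,
\]
where $\epsilon_k^{\pm1}$ is holomorphic and $\mathcal O(|a|^{C\beta})$. Everything has a counterpart in the coordinates $\sP^-$ for $\Re a\le1/4$. There $s_{-k}(P)$ is replaced by $s_{-k}(-P)=\pm s_k(P)$.

For generic real $a$, the $y_{-k}$ form a third coordinate system on $\cB$. Fix $n\ge1$, and let $B_\nu(a)$ be the coefficient of $\prod_iy_{-\nu_i}$ in $y_n$. We argue by induction on $|\nu|$ and then on the number $l$ of parts of $\nu$. Assume that the earlier nonconstant monomials do not occur.

Then $B_\nu\prod_is_{-\nu_i}\epsilon_{\nu_i}$ is the coefficient of $\sP^+_\nu$ in $y_n$, and similarly for $\sP_\nu^-$. Hence
\[
B_\nu(a)\prod_is_{\nu_i}(P)s_{-\nu_i}(P)
\]
extends holomorphically to both half-planes, and so it is entire. It is $\mathcal O(|a|^{2l+2-2(n+|\nu|)+C\beta})=\mathcal O(|a|^{C\beta})$, so it is constant. Unless $n=1$ and $\nu$ is empty, it tends to zero on the positive axis, and therefore it vanishes. Thus $y$ is principal, and \eqref{eq:G} gives
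\begin{equation}\label{eq:lagr}
\ell_n^\pm=c^nG_n(\pm P;c\ell^\pm_{-1},c^2\ell^\pm_{-2},\dots).
\end{equation}

\medskip\noindent\textbf{Step 6: The light cone.}
Take for $W$ the second copy of $\cF$, with $h=a+j$ and $e_k=\frac z2\int_0^{2\pi}X_k(s)\,\d s$, and take $\mathsf h=0$. Then $\cK$ and $T$ act on $\mathcal H$. Let $\bar\cK$ and $\bar T$ be obtained from them by exchanging the two copies of $\cF$.

We first relate $\bar T$ to $T$. Apply the involution of Section~\ref{sec:qg} and rescale the generators. This shows that $\bar T(\lambda)$ is the trace of $\cR_{V'W}\cR_{\cF V'}^{-1}$ over a three-dimensional module $V'$ with parameter proportional to $z^3/\lambda$. That operator is the image of $\cR_{\cF V'}\cR_{V'W}^{-1}$ under the inverse antipode in the factor $V'$. Passing to the dual module, we get
\begin{equation}\label{eq:Tbar}
\bar T(\lambda)=T(c'\omega^3z^3/\lambda),
\end{equation}
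where $c'\neq0$ depends only on $\beta$.

Regard $s=t+x$ and $\bar s=t-x$ as null coordinates on the Minkowski cylinder. By \eqref{eq:exchange}, the field $z\sum_kX_k(s)\otimes X_k(\bar s)$ is periodic in $x$, and it commutes with itself at spacelike separation. Let $\mathsf S(D)$ be the time-ordered exponential of $i$ times its integral over a region $D$ between two Cauchy curves. These operators multiply when regions are stacked.

Let $D$ be the region between the circle $t=0$ and the closed curve formed by the two null segments $[0,2\pi]\times\{0\}$ and $\{0\}\times[0,2\pi]$. The region between this curve and its translate by $(\tau,0)$ is the rectangle $[0,\tau]\times[0,2\pi]$. There the time ordering can be replaced by ordering in $s$, and $\d t\,\d x=\frac12\d s\,\d\bar s$. So the exponential over the rectangle is $e^{i\tau L_0}e^{-i\tau\cK}$.

Cut the region below the translated curve in two ways. With $\mathsf J=L_0\otimes1-1\otimes L_0$, this gives
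\[
e^{-i\tau\cK}\mathsf S(D)=\mathsf S(D)e^{-i\tau(H+\mathsf J)/2},\qquad e^{-i\tau\bar\cK}\mathsf S(D)=\mathsf S(D)e^{-i\tau(H-\mathsf J)/2}.
\]
The formal ground state of $H$ has $\mathsf J=0$. Its image $\Psi$ under $\mathsf S(D)$ is therefore a joint eigenvector of $\cK$ and $\bar\cK$, and both eigenvalues equal half the lowest eigenvalue of $H$.

The lowest order term of any such joint eigenvector is a multiple of $\Omega$, so $\Psi$ is unique up to a scalar. By Step 1 and \eqref{eq:Tbar}, it is thus an eigenvector of $T$ and $\bar T$. It lies in the range of $\Pi$, so it defines a character of $\cB$. The exchanged construction gives a second character.

Let $\Lambda$ and $\ell_n$ be the values of $\Lambda^+$ and $\ell^+_n$ under the first character. By \eqref{eq:Tbar}, the eigenvalue of $\bar T$ is $\chi[\bar\Lambda]$, where $\bar\Lambda(\lambda)=1/\Lambda(c'z^3/\lambda)$. This is a perturbation of $\zeta^{-1}$. By the injectivity of $\chi$, it is the value of $\Lambda^-$ under the second character. The corresponding value of $\ell_n^-$ is $(c'z^3)^{-n}\ell_{-n}$.

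Put $\mu=c^2c'z^3$. The two relations \eqref{eq:lagr} now say that $\ell_n=c^nA_n$ and $\ell_{-n}=(cc'z^3)^n\bar A_n$, with $A_n,\bar A_n$ as in \eqref{eq:fixed}. Then \eqref{eq:universal} becomes \eqref{eq:series}.
\end{proof}

\section{Thermodynamic limits}\label{sec:limits}

Two neutral configurations in disjoint slabs of the cylinder have no interaction on average when one of them is rotated. By Jensen's inequality, $\Xi_{L+L'}\ge\Xi_L\Xi_{L'}$. Hence the limit $\cE\le\beta a^2$ exists.

\subsection{Analyticity on the cylinder}

\begin{proposition}\label{prop:analytic}
The function $\cE$ is finite and real-analytic on $z\ge0$, $|a|<1/2$. Its Taylor coefficients at $z=a=0$ are analytic in $\beta\in(0,1/2)$. For small $\beta$ they are those of the lowest eigenvalue of $H$.
\end{proposition}

\begin{proof}
\textbf{Step 1: A compact operator.}
Divide the cylinder into blocks of length $\delta$. Let $X$ be a configuration in finitely many consecutive blocks, padded by an empty half block at each end. Let $O(X)$ be the corresponding product of vertex operators and factors $e^{-tH_0}$ on $\mathcal H$. It equals $e^{-\beta E}$ times a normal-ordered operator, and the latter does not change when the charges are spread over circles inside the padded slab.

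For a smeared charge $\sigma$, the same operator multiplied by $e^{-\beta D_G(\sigma)}$ is a contraction. Indeed, it is a limit of products of unitaries and factors $e^{-tH_0}$. Lemma~\ref{lem:onsager} therefore gives
\[
\|O(X)\|\le C^NC_\delta^{N'}\sW_1^\beta,
\]
where $N'$ counts the particles within distance one of the ends. The same bound holds after a compact factor $e^{-\delta H_0/4}$ is split off.

Let $B_n$ be the grand canonical integral of $O(X)$ over configurations in $n$ blocks, none of them empty. Thus $B_0=e^{-\delta H_0}$. Such a configuration has at least $n$ particles. Double the fugacity, and use H\"older's inequality and Lemma~\ref{lem:stability} with a slightly larger $\beta$. This gives $\|B_n\|\le C_\delta2^{-n}e^{Cn\delta}$ for bounded $z$, with $C$ independent of $\delta$.

For small $\delta$, the operator $M(u)=\sum_nu^{n+1}B_n$ is therefore compact, and it is holomorphic in $|u|<3/2$, $z$ and $a$. Cutting at the empty blocks gives
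\begin{equation}\label{eq:renewal}
\sum_{n\ge0}u^{n+1}e^{-\beta a^2\delta}\,\Xi_{n\delta}=\langle\Omega,M(1-M)^{-1}\Omega\rangle .
\end{equation}

\medskip\noindent\textbf{Step 2: Simplicity.}
Let $u,z>0$. Let $\mathcal C$ be the closed convex cone generated by the vectors $O(X)\Omega$, and restrict $M$ to its closed span. These vectors have positive inner products. So $\mathcal C$ is a proper cone contained in its dual, and it is invariant under $M$.

Let $\psi\in\mathcal C$ and $\psi^*\in\mathcal C^*$ be nonzero right and left eigenvectors for the spectral radius. We claim that $\langle\psi^*,\psi\rangle>0$.

Pair $\psi$ with the coherent vectors of the sector $j$ whose parameters in the two factors are complex conjugate. These vectors are total in the sector, and the pairing is a nonnegative log-convex function of the parameter. If it vanishes at the origin, it vanishes identically. So $\psi$ has positive overlap with the vacuum of some sector $j$. Let $X_1$ consist of a long empty stretch followed by charges of total charge $-j$. Then $\langle\Omega,O(X_1)\psi\rangle>0$.

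If $\langle\psi^*,\psi\rangle=0$, then $\langle\psi^*,M^m\psi\rangle=0$ for all $m$. By positivity, $\langle\psi^*,O(X)\psi\rangle=0$ for every $X$. Let $X$ consist of $X_1$, an empty stretch whose length tends to infinity, and an arbitrary $X_2$. We get $\langle\psi^*,O(X_2)\Omega\rangle=0$, so $\psi^*=0$. This proves the claim. The same argument shows that $\langle\Omega,\psi\rangle$ and $\langle\psi^*,\Omega\rangle$ are positive.

By the Krein--Rutman theorem, the spectral radius is a pole of the resolvent whose leading coefficient is positive. At a pole of higher order, that coefficient would have square zero, contradicting the claim. If the eigenspace had dimension at least two, a boundary ray of its cone and a supporting functional would also contradict the claim. So the eigenvalue is algebraically simple, and hence analytic. This is clear for $z=0$ as well.

The eigenvalue divided by $u$ is nondecreasing in $u$. By \eqref{eq:renewal}, the eigenvalue equals one exactly at $u=e^{\delta\cE}$. The implicit function theorem shows that $\cE$ is analytic.

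Each Taylor coefficient of $M$ in $z$ involves finitely many particles, and it is holomorphic in $\beta$ near $(0,1/2)$. This gives the second assertion. Finally, \eqref{eq:renewal} shows that $-L^{-1}\log\Xi_L\to\cE$ along $L\in\delta\Z$ for small complex $z$. This gives the third.
\end{proof}

\subsection{Independence of the geometry}
Dilating a surface by $R$ is the same as multiplying $z$ by $R^{2-2\beta}$. We therefore fix the surface and put $z=R^{2-2\beta}$. By neutrality we may instead give charge $k$ the fugacity $R^{2-\beta k^2}$. In a planar conformal coordinate with metric $\varrho|\d w|$, the kernel becomes $-\log|w|$ and the fugacity becomes $(R\varrho)^{2-\beta k^2}$. For the sphere, $\varrho=2/(1+|w|^2)$.

Let $p_0=\limsup_{R\to\infty}(\pi R^2)^{-1}\log\Xi$ for the unit disc. It is finite by Lemmas~\ref{lem:onsager} and~\ref{lem:stability}.

\begin{proposition}\label{prop:shape}
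As $R\to\infty$, we have $R^{-2}\log\Xi\to p_0\cdot\mathrm{area}$ for the unit disc and the unit sphere, and $-R^{-2}\cE(z,0)\to2\pi p_0$. If $p_0>0$, then
\begin{equation}\label{eq:legendre}
\frac1N\log\mathcal Z_N=\beta\log\frac N{4\pi e}+\frac13\log\frac4{27}+(1-\beta)\log\frac{p_0}{1-\beta}+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Write $A=R^2\cdot\mathrm{area}$. On the cylinder, all estimates will be uniform in $L\ge1$.

\medskip\noindent\textbf{Step 1: The lower bound.}
Fix $\epsilon>0$. Choose sufficiently many radii $1\ll R_1\ll\dots\ll R_m$ that attain $p_0$ up to $\epsilon$. For each of them, a single term of $\Xi$, with $3n_i$ particles, attains $p_0$ up to $2\epsilon$.

Divide the surface into pieces on which $\varrho$ is nearly constant. For large $R$ we can pack all but a fraction $\epsilon$ of the area with $\lfloor c_iR^2\rfloor$ coordinate discs of dilated radius about $R_i$, for suitable $c_i$. Neutral configurations in disjoint discs do not interact on average under independent rotations. By Jensen's inequality, the single term of $\Xi$ with $n=\sum n_i\lfloor c_iR^2\rfloor$ is at least $e^{(p_0-C\epsilon)A}$. For the cylinder, apply this to the annulus $L=1$ and use supermultiplicativity.

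\medskip\noindent\textbf{Step 2: Charge fluctuations.}
We work in the stereographic plane, or on the flat cylinder with $\varrho=1$. Let $S(\xi)=\mathbb E|\sum_jk_je^{i\xi\cdot w_j}|^2$.

For $\Lambda\ge R$, split off $K_0(\Lambda|w|)$ from the Coulomb kernel. The remainder has Fourier transform $2\pi\Lambda^2/(|\xi|^2(|\xi|^2+\Lambda^2))$, and its value at the origin is $\log\Lambda+\mathcal O(1)$. Let $I_\Lambda\ge0$ be its energy, including the diagonal terms. Lemmas~\ref{lem:onsager} and~\ref{lem:stability} and Jensen's inequality give, for any $t>0$,
\[
\log\Xi+\beta\,\mathbb EI_\Lambda+t\,\mathbb EN\le C_tA+\beta\,\mathbb E\sum_ik_i^2\log\frac\Lambda{R\varrho(w_i)} .
\]
To justify this, one first bounds the number of particles and then removes the bound. On the sphere, $\mathbb E\sum|\log\varrho(w_i)|=C\,\mathbb EN$ by rotation invariance. Taking $\Lambda=R$ and $t$ large gives $\mathbb EN\le CA$. Then
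\begin{equation}\label{eq:S}
\int_{|\xi|\le\Lambda}S(\xi)|\xi|^{-2}\,\d\xi\le CA\big(1+\log(\Lambda/R)\big).
\end{equation}
On the sphere, the region $|w|>C'R$ is empty with probability at least $1/2$ if $C'$ is large. We condition on this event, which preserves \eqref{eq:S}.

\medskip\noindent\textbf{Step 3: Localization.}
Fix $\alpha>1$ and a large $M$. Let $\nu$ be the following measure on discs $B$: the radius $l$ has $\log l$ uniform in $[-2M,-M]$, and the centre has density $1/\pi l^2$. Every point is covered with total mass one. Let $Q_B$ be the charge in $B$, and let $E_B$ be the planar energy of the particles in $B$ plus $Q_B^2\log(\alpha l)$. Then
\[
E-\int E_B\,\d\nu=\sum_{i,j}k_ik_j\,\mathsf g(w_i-w_j).
\]
Here the continuous function $\mathsf g$ is the Coulomb kernel minus the average over $l$ of $\mathsf u(w/l)$. The function $\mathsf u(w)$ is $\log(\alpha/|w|)$ times the relative overlap of two unit discs at distance $|w|$.

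The transform $\hat{\mathsf u}$ is bounded, and it equals $2\pi|\xi|^{-2}+\mathcal O(|\xi|^{-5/2})$ at infinity. Averaging over $l$ gives
\[
\hat{\mathsf g}(\xi)\ge-CM^{-1}|\xi|^{-2}\min\big(1,e^M|\xi|^{-1/2}\big).
\]
By \eqref{eq:S}, $\mathbb EE\ge\int\mathbb EE_B\,\d\nu-CA/M$ for large $R$.

By Shearer's inequality, the relative entropy of the Gibbs measure with respect to the ideal gas is at least the $\nu$-integral of the relative entropies of its restrictions. The Gibbs variational principle now gives
\begin{equation}\label{eq:loc}
\log\Xi\le\int\log\Xi^*\big(Rl\sup\nolimits_B\varrho\big)\,\d\nu(B)+CA/M+\log2 .
\end{equation}
The integral runs over the discs that meet the region accessible to the particles. The function $\Xi^*(s)$ is the partition function of all configurations in the unit disc, neutral or not, with energy $E_B$ and fugacities $s^{2-\beta k^2}$.

\medskip\noindent\textbf{Step 4: Neutralization.}
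The kernel $\log(c/|w|)$ is positive definite on a disc of radius $c$. So Lemmas~\ref{lem:onsager} and~\ref{lem:stability}, with $\eta=1/s$, bound the sector of charge $Q$ in $\Xi^*(s)$ by $e^{Cs^2-c_\alpha Q^2}$ for large $s$. Hence only the sectors with $|Q|\le C_\alpha s$ matter.

Neutralize such a sector with at most $|Q|+3$ particles, placed independently and uniformly in $\alpha\le|w|\le\alpha+1/s$. Their mean contribution to the energy is $Q^2\log\alpha+\mathcal O(s)$. By Jensen's inequality, $\Xi^*(s)$ is at most $e^{Cs\log s}$ times the neutral partition function of a disc of dilated radius $\alpha s+1$. Together with $\Xi^*(s)-1=\mathcal O(s^{2-4\beta})$ for small $s$, this gives
\[
\log\Xi^*(s)\le(\alpha^2p_0+\epsilon)\pi s^2+C_{\alpha,\epsilon}s^{2-4\beta},\qquad s>0 .
\]
The last term contributes $o(A)$ to \eqref{eq:loc}. On the sphere its contribution is $\mathcal O(R^{2-4\beta}\log R+R^{4\beta})$. Let $R\to\infty$, then $M\to\infty$, and finally $\alpha\to1$ and $\epsilon\to0$. This gives the upper bound.

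\medskip\noindent\textbf{Step 5: The canonical ensemble.}
The $n$th term of $\Xi$ on the sphere is $(4\pi z)^N\mathcal Z_N/(n!(2n)!)$. Bounding it by $\Xi$ and optimizing over $z$ gives the upper bound in \eqref{eq:legendre}. Step 1 gives the lower bound, up to $\mathcal O(\epsilon)$, along a sequence of $n$ with bounded gaps. The gaps are filled by $\mathcal Z_{N+3}\ge\mathcal Z_N\mathcal Z_3$, which again follows from Jensen's inequality.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Existence and uniqueness of the Bethe roots were shown in Lemma~\ref{lem:local} and Proposition~\ref{prop:bethe}.

We determine the constant $C_\beta$ of Proposition~\ref{prop:formal} from the first order at $a=0$. By the complex Selberg integral \cite{DF,Ao}, the coefficient of $z^3$ in $\cE(z,0)$ is
\[
-\pi\int_{\C^2}|w_1-w_2|^{2\beta}\prod_{i=1}^2|w_i|^{\beta-2}|1-w_i|^{-4\beta}\,\d^2w_i=-2\pi^3\frac{\gamma(\beta)^3\gamma(\beta/2)}{\gamma(2\beta)\gamma(3\beta/2)} .
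\]
By \eqref{eq:series} and \eqref{eq:G1}, the coefficient of $\mu$ in $\cE_B(\mu,0)$ is
\[
-2\vartheta_1G_1(0;0)^2=-\frac{\gamma(\beta)^3\gamma(\beta/2)^3}{2\gamma(3\beta/2)} .
\]
Hence $C_\beta z^3$ is the quantity $\mu$ of \eqref{eq:mu}.

With this value of $\mu$, each Taylor coefficient of $\cE-\cE_B$ at $z=a=0$ is analytic in $\beta\in(0,1/2)$, by Propositions~\ref{prop:bethe} and~\ref{prop:analytic}. By Proposition~\ref{prop:formal} it vanishes for uncountably many $\beta$, so it vanishes for all $\beta$. Both functions are analytic in $(z,a)$. Thus \eqref{eq:energy} holds for all $z>0$ and $|a|<1/2$. Proposition~\ref{prop:asym} then gives \eqref{eq:finitesize}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
For $z=R^{2-2\beta}$ we have $p(z)=R^2p(1)$. Comparing \eqref{eq:finitesize} with Proposition~\ref{prop:shape} gives $p_0=p(1)$. The theorem follows from Proposition~\ref{prop:shape} by scaling.
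\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Insert $p_0=p(1)$ into \eqref{eq:legendre} and use $(1-\beta)\rho=1/3$. The powers of $\pi$ cancel, and the right-hand side becomes $\beta\log N-\mathsf f(\beta)+o(1)$.
\end{proof}

\end{document}
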